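\documentclass[12pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tmix}{\mathrm{t}_{\textsc{mix}}}
\newcommand{\wmix}{\mathrm{w}_{\textsc{mix}}}
\newcommand{\trel}{\mathrm{t}_{\textsc{rel}}}
\newcommand{\dtv}{\mathrm{d}_{\textsc{tv}}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Varent}{\mathrm{Varent}}

\title{Varentropy, dimension and the growth of groups}
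\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which random walks on groups enjoy a time-uniform concentration of information: the varentropy of a symmetric, finitely supported walk is bounded if and only if the group it generates is virtually nilpotent. In that case, the varentropy converges to a limit which is at least half the growth degree, with equality precisely for virtually Abelian groups. Behind this lies a two-sided comparison between varentropy and entropy dimension, which holds on every group with universal constants and optimal exponents, without any assumption of curvature or conjugacy invariance. The lower bound extends to all finite reversible Markov chains. There, it shows that cutoff can only occur if the varentropy diverges, and yields a sharp lower bound on the width of the mixing window.
\end{abstract}

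\tableofcontents

\section{Introduction}
\subsection{Concentration of information}
When a random variable $X$ has density $f$ with respect to some reference measure, the quantity $-\log f(X)$ is called its \emph{information content}. Its mean is the entropy of $X$, and its variance is the \emph{varentropy}:
\begin{eqnarray*}
\Varent(X) & := & \Var\left(\log f(X)\right).
\end{eqnarray*}
A small varentropy means that $X$ is, for most purposes, uniformly distributed on a set whose size is dictated by the entropy. Bounding it is therefore the quantitative way of proving an Asymptotic Equipartition Property. The model result is due to Bobkov and Madiman \cite{BM}: a log-concave vector in $\dR^d$ has varentropy $O(d)$, no matter how large its entropy is.

Hermon, Huang, Pedrotti and Salez \cite{HHPS} obtained a counterpart on discrete groups. They proved that a reversible, conjugacy-invariant random walk with $d$ generators satisfies
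\begin{eqnarray}
\label{eq:HHPS}
\sup_{t\ge 0}\Varent(X_t) & \le & 16\,d.
\end{eqnarray}
Further estimates have been found since, for non-negatively curved chains \cite{PS}, for Abelian groups \cite{BHS}, and for walks driven by many random generators \cite{Zhu}. All of them are upper bounds, and all require some form of commutativity, curvature or randomness. The hypothesis of (\ref{eq:HHPS}) is in fact very restrictive on infinite groups: a group generated by a finite conjugacy-invariant set has a center of finite index.

Two basic questions are thus left open. For which groups does an estimate such as (\ref{eq:HHPS}) hold? And why does a dimension always appear on the right-hand side? We answer both here.

\subsection{Setup and main results}
Let $\dX$ be a non-trivial discrete group, finite or not. Let $\mu$ be a probability measure on $\dX$ whose support is finite and generates $\dX$, and such that $\mu(z)=\mu(z^{-1})$ for all $z$. Nothing else will be assumed. We write $(X_t)_{t\ge 0}$ for the random walk started at the identity, with generator
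\begin{eqnarray*}
(L\varphi)(x) & := & \sum_{z\in\dX}\mu(z)\left(\varphi(xz)-\varphi(x)\right).
\end{eqnarray*}
Its heat kernel is $f_t(x):=\PP(X_t=x)$, and we set
\begin{eqnarray}
\label{def:IHV}
\cI_t\ :=\ -\log f_t(X_t),\qquad H(t)\ :=\ \EE[\cI_t],\qquad V(t)\ :=\ \Var(\cI_t).
\end{eqnarray}
For Brownian motion in $\dR^d$, the two quantities $tH'(t)$ and $V(t)$ are both equal to $d/2$ at all times. This suggests comparing, on an arbitrary group, the \emph{entropy dimension} and the \emph{maximal varentropy}:
\begin{eqnarray*}
D_\star\ :=\ \sup_{t>0}\,tH'(t), & \qquad & V_\star\ :=\ \sup_{t>0}\,V(t).
\end{eqnarray*}
The first involves only the mean of the information content, and the second only its fluctuations. Nevertheless, each controls the other.

\begin{theorem}[Varentropy versus dimension]\label{th:main}
For every pair $(\dX,\mu)$ as above,
\begin{eqnarray}
\label{eq:main}
D_\star\ \le & V_\star & \le\ 180\,(1+D_\star)^2.
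\end{eqnarray}
The first inequality also holds asymptotically:
\begin{eqnarray}
\label{eq:limsup}
\limsup_{t\to\infty}\,tH'(t) & \le & \limsup_{t\to\infty}\,V(t).
\end{eqnarray}
The second comes with exponential tails: if $D_\star<\infty$, then for all $t,\lambda>0$,
\begin{eqnarray}
\label{eq:tails}
\PP\left(|\cI_t-H(t)|>\lambda(1+D_\star)\right) & \le & 10\,e^{-\lambda/3}.
\end{eqnarray}
\end{theorem}

\begin{remark}[Sharpness]
Neither exponent in (\ref{eq:main}) can be improved. For simple random walk on $\dZ^d$, both $D_\star$ and $V_\star$ are proportional to $d$, by tensorization. If instead $\mu$ is uniform on a group of order $n$, then $D_\star\le\log n$ by concavity of $H$, whereas $V(\log 2)=\frac14(1-n^{-2})\log^2(n+1)$. Finally, (\ref{eq:limsup}) is an equality on $\dZ^d$.
\end{remark}

Thus, every bound of Bobkov--Madiman type is a bound on the dimension, and conversely. For instance, (\ref{eq:HHPS}) now implies $H'(t)\le 16d/t$ for all $t>0$. Our second result translates this principle into algebra. Recall that a group has a property \emph{virtually} if some subgroup of finite index has it. In a virtually nilpotent group, the ball of radius $r\ge1$ has cardinality of order $r^Q$, for an integer $Q$ called the \emph{growth degree}.

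\begin{theorem}[Groups with bounded varentropy]\label{th:groups}
The following are equivalent:
\begin{enumerate}[(i)]
\item the varentropy $V(t)$ remains bounded as $t\to\infty$;
\item the group $\dX$ is virtually nilpotent.
\end{enumerate}
When they hold, the varentropy converges, and
\begin{eqnarray*}
\lim_{t\to\infty}\Varent(X_t) & \ge & \frac Q2,
\end{eqnarray*}
with equality if and only if $\dX$ is virtually Abelian.
\end{theorem}

In particular, the boundedness of the varentropy does not depend on $\mu$. The closest results that we know of are the entropic versions of Gromov's theorem \cite{Gromov} due to Tao \cite{Tao17} and Blachar \cite{Blachar}, in which the entropy is \emph{assumed} to grow slowly. Condition (i) says nothing about the size of the entropy: the point is that the information content cannot grow without fluctuating. This remains true, with a universal constant, at the opposite end of the spectrum.

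\begin{corollary}[Positive entropy]\label{co:avez}
Let $\mathfrak h:=\lim_{t\to\infty}H(t)/t$ denote the asymptotic entropy of the walk. Then
\begin{eqnarray*}
\liminf_{t\to\infty}\frac{\Varent(X_t)}{t} & \ge & 2\mathfrak h.
\end{eqnarray*}
\end{corollary}

\subsection{Relation to the cutoff phenomenon}
Our lower bound does not use the group structure. Consider an irreducible continuous-time Markov chain on a finite set with at least two points, reversible with respect to a law $\pi$ whose smallest entry is $\pi_{\min}$. We keep the definitions (\ref{def:IHV}), with $f_t$ now denoting the density of $X_t$ with respect to $\pi$, and we let $V_\star$ be the supremum of $V(t)$ over all times and all initial states. Write $\tmix(\varepsilon)$ for the time at which the worst-case total-variation distance to $\pi$ drops to $\varepsilon$, and
\begin{eqnarray*}
\wmix(\varepsilon) & := & \tmix(\varepsilon)-\tmix(1-\varepsilon),\qquad \varepsilon\in(0,1/2),
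\end{eqnarray*}
for the width of the mixing window. A sequence of chains exhibits \emph{cutoff} if $\wmix(\varepsilon)$ is negligible compared with $\tmix(1-\varepsilon)$, for each $\varepsilon$. The recent interest in varentropy stems from an estimate of Salez \cite{Salez}, which implies
\begin{eqnarray}
\label{eq:salez}
\wmix(\varepsilon) & \le & \frac{2\,\trel}{\varepsilon^2}\left(1+\sqrt{V_\star}\right),
\end{eqnarray}
where $\trel$ is the relaxation time. Better upper bounds are now available for several classes of chains \cite{PS,PS2,BHS}. Read on its own, (\ref{eq:salez}) suggests that a smaller varentropy means a sharper transition. It turns out that a small varentropy \emph{prevents} cutoff.

\begin{theorem}[Lower bound on the mixing window]\label{th:window}
For every reversible chain as above and every $\varepsilon\in(0,1/2)$,
\begin{eqnarray*}
\wmix(\varepsilon) & \ge & \frac{2(1-2\varepsilon)\,\tmix(1-\varepsilon)}{\sqrt{\min\left\{V_\star,\frac12\log\frac1{\pi_{\min}}\right\}}}.
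\end{eqnarray*}
In particular, cutoff forces $V_\star\to\infty$.
\end{theorem}

Every time-uniform varentropy estimate therefore bounds the window from both sides. Applying this to (\ref{eq:HHPS}) gives the following.

\begin{corollary}[How abrupt can a conjugacy-invariant walk be?]
A reversible, conjugacy-invariant walk with $d$ generators on a finite group satisfies
\begin{eqnarray*}
\wmix(\varepsilon) & \ge & \frac{1-2\varepsilon}{2\sqrt d}\,\tmix(1-\varepsilon).
\end{eqnarray*}
\end{corollary}

The order $\tmix/\sqrt d$ is attained by random Cayley graphs of suitable Abelian groups with $1\ll d\ll\log|\dX|$, see \cite{HOT}. Random generators thus produce the sharpest cutoff possible in this class.

We stress that our results do not settle Peres's conjecture that vertex-transitive expanders of bounded degree exhibit cutoff. On a Cayley expander, Theorem \ref{th:main} gives a varentropy of order at most $\log^2|\dX|$, whereas cutoff amounts to a bound $o(\log^2|\dX|)$ at the mixing time \cite{SalezExp}.

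\section{Proof of Theorems \ref{th:main} and \ref{th:window}}

To bound the varentropy from below, we regard $X_t$ as a \emph{clock}, and ask how accurately the time $t$ can be read from it. An information content that grows quickly and fluctuates little would make a very accurate clock. On the other hand, a reversible clock necessarily loses accuracy as it runs. Section \ref{sec:fisher} turns this conflict into a differential inequality, whose consequences are collected in Section \ref{sec:lower}. The upper bound rests on an unrelated observation about products of independent elements, and is proved in Section \ref{sec:upper}.

\subsection{Fisher information in time}
\label{sec:fisher}
We treat groups and finite reversible chains together. In both cases, $f_t$ is the density of $X_t$ with respect to a reversible measure $\pi$, which is the counting measure in the group case. We have $f_t>0$ and $\partial_tf_t=Lf_t$ for $t>0$. The conductances $c(x,y):=\pi(x)L(x,y)$, defined for $x\ne y$, are symmetric, and we write $\nabla\varphi(x,y):=\varphi(y)-\varphi(x)$. Viewing time as a statistical parameter, we introduce the score, the Fisher information and the \emph{time resolution}:
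\begin{eqnarray*}
u_t\ :=\ \partial_t\log f_t,\qquad F(t)\ :=\ \EE\left[u_t^2(X_t)\right],\qquad \sigma(t)\ :=\ \frac1{\sqrt{F(t)}}.
\end{eqnarray*}

\begin{proposition}[Loss of resolution]\label{pr:key}
The functions $H'$, $V$ and $F$ are positive on $(0,\infty)$, the function $\sigma$ is increasing, and for all $t>0$,
\begin{eqnarray}
\label{eq:CR}
\sigma(t)H'(t) & \le & \sqrt{V(t)},\\
\label{eq:TUR}
\sigma^2(t) & \ge & \int_0^t\frac{2\,\dd s}{H'(s)},\\
\label{eq:key}
\sigma(t) & \ge & \int_0^t\frac{\dd s}{\sqrt{V(s)}}.
\end{eqnarray}
Moreover, every bounded function $\varphi$ on the state space satisfies
\begin{eqnarray}
\label{eq:speed}
\left|\frac{\dd}{\dd t}\EE[\varphi(X_t)]\right| & \le & \frac{\sqrt{\Var(\varphi(X_t))}}{\sigma(t)}.
\end{eqnarray}
\end{proposition}

The ingredients of the proof have a history. The bounds (\ref{eq:CR}) and (\ref{eq:speed}) are Cram\'er--Rao inequalities. Their use with time as the parameter, together with the monotonicity of $F$, can be found in the work of Ito and Dechant \cite{ID}. The bound (\ref{eq:TUR}) is in the spirit of the thermodynamic uncertainty relation \cite{BS}, and its derivation resembles Villani's proof of the concavity of entropy power \cite{Villani}, with the spatial Fisher information replaced by the temporal one. What matters for us is that the two estimates combine into (\ref{eq:key}), from which the entropy has disappeared.

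Let us first deal with convergence issues, which only arise on infinite groups.

\begin{lemma}[Regularity]\label{lm:reg}
Let $P_t$ be a fixed polynomial in the three functions $u_t$, $\partial_t^2f_t/f_t$ and $\log f_t$. Then the series
\begin{eqnarray*}
\sum_x\pi(x)f_t(x)|P_t(x)| & \textrm{and} & \sum_{x\ne y}c(x,y)\left(f_t(x)+f_t(y)\right)|P_t(x)|
\end{eqnarray*}
converge, locally uniformly in $t\in(0,\infty)$.
\end{lemma}
\begin{proof}
Realize $X_t$ as a product of $N$ independent samples from $\mu$, where $N$ is a Poisson variable with mean $t$. Differentiating the formula $f_t=\sum_ne^{-t}\frac{t^n}{n!}\mu^{\star n}$ gives
\begin{eqnarray*}
u_t(X_t)\ =\ \EE\left[\left.\frac Nt-1\,\right|X_t\right], & \quad & \frac{\partial_t^2f_t}{f_t}(X_t)\ =\ \EE\left[\left.\left(\frac Nt-1\right)^2-\frac N{t^2}\,\right|X_t\right].
\end{eqnarray*}
Also, $e^{-t}(t\mu_{\min})^N/N!\le f_t(X_t)\le1$, where $\mu_{\min}$ is the least positive value of $\mu$. Hence $\EE[P_t^2(X_t)]$ is locally bounded in $t$. By Cauchy--Schwarz, the elements of word length larger than $r$ contribute at most $\sqrt{\EE[P_t^2(X_t)]\PP(N>r)}$ to the first series, which proves its local uniform convergence. The second series reduces to the first, because $\sum_yc(x,y)\le1$ and $\sum_yc(x,y)f_t(y)\le f_t(x)(1+u_t(x))$.
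\end{proof}

In particular, $H$, $V$ and $F$ are continuously differentiable on $(0,\infty)$, their derivatives can be computed term by term, and all the sums below converge absolutely.

\begin{proof}[Proof of Proposition \ref{pr:key}]
We drop the time index. Since $\EE[u(X)]=0$, the time derivative of $\EE[\varphi(X)]$ equals $\Cov(u(X),\varphi(X))$, and likewise $H'=\Cov(u(X),\cI)$. The Cauchy--Schwarz inequality then gives
\begin{eqnarray}
\label{eq:CS1}
\left|\frac{\dd}{\dd t}\EE[\varphi(X)]\right|^2\ \le\ F\,\Var(\varphi(X)), & \qquad & (H')^2\ \le\ FV.
\end{eqnarray}
Next, we use $fu=Lf$ and sum by parts to obtain
\begin{eqnarray}
\label{eq:parts}
H'\ =\ \frac12\sum_{x\ne y}c\,\nabla f\,\nabla\log f, & \qquad & F\ =\ -\frac12\sum_{x\ne y}c\,\nabla f\,\nabla u.
\end{eqnarray}
The function $f$ is not constant: on an infinite group because it is summable, and on a finite set because $e^{tL}$ is injective and fixes constants. Thus $H'>0$ by irreducibility, and (\ref{eq:CS1}) yields $F,V>0$, as well as (\ref{eq:CR}) and (\ref{eq:speed}).

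We now differentiate $F=\sum_x\pi\,(Lf)^2/f$. This gives
\begin{eqnarray*}
F' & = & \sum_x\pi(x)\left[2u(x)L(fu)(x)-u^2(x)Lf(x)\right]\\
& = & \sum_{x\ne y}c(x,y)\left[2f(y)u(x)u(y)-f(y)u^2(x)-f(x)u^2(x)\right]\\
& = & \sum_{x\ne y}c(x,y)\left[f(y)u^2(y)-f(x)u^2(x)-f(y)\left(u(y)-u(x)\right)^2\right].
\end{eqnarray*}
Because $c$ is symmetric, the first two terms cancel, and the factor $f(y)$ in the third may be replaced by $m(x,y):=\frac12(f(x)+f(y))$. In other words,
\begin{eqnarray}
\label{eq:Fprime}
-F' & = & \sum_{x\ne y}c\,m\,(\nabla u)^2.
\end{eqnarray}
The logarithmic mean of two positive numbers is at most their arithmetic mean, so that $(\nabla f)^2/m\le\nabla f\,\nabla\log f$. We may therefore apply Cauchy--Schwarz to the expression of $F$ in (\ref{eq:parts}), and recognize $-F'$ and $H'$ in the two resulting factors:
\begin{eqnarray*}
F^2 & \le & \frac14\left(\sum_{x\ne y}c\,m\,(\nabla u)^2\right)\left(\sum_{x\ne y}c\,\frac{(\nabla f)^2}{m}\right)\ \le\ -\frac12F'H'.
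\end{eqnarray*}
In terms of $\sigma^2=1/F$, this reads $(\sigma^2)'\ge2/H'$. Hence $\sigma$ is increasing, and (\ref{eq:TUR}) follows by integrating over $[\eta,t]$ and letting $\eta\to0$. Finally, (\ref{eq:CR}) allows us to write
\begin{eqnarray*}
\sigma' & \ge & \frac1{\sigma H'}\ \ge\ \frac1{\sqrt V},
\end{eqnarray*}
and the same integration yields (\ref{eq:key}).
\end{proof}

\begin{remark}[The Gaussian case]
Brownian motion in $\dR^d$ has $\sigma(t)=t\sqrt{2/d}$, and achieves equality in (\ref{eq:CR}), (\ref{eq:TUR}) and (\ref{eq:key}) simultaneously.
\end{remark}

\subsection{Lower bounds}
\label{sec:lower}
Combining (\ref{eq:CR}) with (\ref{eq:key}), we arrive at
\begin{eqnarray}
\label{eq:local}
\forall t>0,\qquad H'(t) & \le & \sqrt{V(t)}\left(\int_0^t\frac{\dd s}{\sqrt{V(s)}}\right)^{-1}.
\end{eqnarray}
The right-hand side is at most $V_\star/t$, which is the first inequality in (\ref{eq:main}). Similarly, if $V\le a$ on $[t_0,\infty)$, then (\ref{eq:local}) gives $H'(t)\le a/(t-t_0)$ for $t>t_0$, and this proves (\ref{eq:limsup}).

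On a group, the function $H$ is concave \cite{KV}. Indeed, $H(t+s)-H(t)$ is the mutual information between $X_s$ and $X_{s+t}$, which is non-increasing in $t$ by the data-processing inequality.

\begin{proof}[Proof of Corollary \ref{co:avez}]
We may assume that $\mathfrak h>0$. By concavity, $H'(t)\to\mathfrak h$. Thus, (\ref{eq:CR}) and (\ref{eq:TUR}) give
\begin{eqnarray*}
V(t) & \ge & H'(t)^2\int_0^t\frac{2\,\dd s}{H'(s)}\ =\ (2\mathfrak h+o(1))\,t,
\end{eqnarray*}
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:window}]
Set $s:=\tmix(1-\varepsilon)$ and $t:=\tmix(\varepsilon)$. There is nothing to prove if $s=0$. Otherwise, we can choose an initial state $o$ from which the distance to equilibrium at time $s$ is exactly $1-\varepsilon$. At time $t$, this distance is at most $\varepsilon$. We now apply (\ref{eq:speed}) to indicator functions, whose variance is at most $1/4$, and use the monotonicity of $\sigma$:
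\begin{eqnarray*}
1-2\varepsilon & \le & \dtv\left(\mathrm{law}(X_s),\mathrm{law}(X_t)\right)\ \le\ \frac{t-s}{2\sigma(s)}.
\end{eqnarray*}
It remains to bound $\sigma(s)$ from below. First, (\ref{eq:key}) gives $\sigma(s)\ge s/\sqrt{V_\star}$. Second, $H(0)=\log\pi(o)$, while $H(s)\le0$ because $-H(s)$ is a relative entropy. Thus, (\ref{eq:TUR}) and Cauchy--Schwarz give
\begin{eqnarray*}
\sigma^2(s) & \ge & \frac{2s^2}{H(s)-H(0)}\ \ge\ \frac{2s^2}{\log(1/\pi_{\min})},
\end{eqnarray*}
which concludes the proof.
\end{proof}

\subsection{The information content of a product}
\label{sec:upper}
From now on, we work on a group. The upper bound in Theorem \ref{th:main} comes from the fact that a product of independent elements is essentially at least as surprising as the \emph{most surprising} of its factors. Large fluctuations at time $t$ would therefore raise the entropy at time $kt$. A related comparison, for two factors, appears in Tao's entropic sumset theory \cite{Tao10}.

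\begin{lemma}[Product versus maximum]\label{lm:max}
Fix $t>0$ and an integer $k\ge1$. Let $Y_j:=X_{(j-1)t}^{-1}X_{jt}$ for $1\le j\le k$, and $M:=\max_{j}\{-\log f_t(Y_j)\}$. Then
\begin{eqnarray*}
\EE\left[e^{M-\cI_{kt}}\right] & \le & k.
\end{eqnarray*}
\end{lemma}
\begin{proof}
The variables $Y_1,\ldots,Y_k$ are independent with law $f_t$. Given all of them except $Y_j$, we have $X_{kt}=aY_jb$ for some fixed $a,b\in\dX$. The conditional expectation of $f_{kt}(X_{kt})/f_t(Y_j)$ is therefore $\sum_yf_{kt}(ayb)=1$. Bounding the maximum by the sum completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
We may assume that $K:=1+D_\star$ is finite. By definition of $D_\star$,
\begin{eqnarray}
\label{eq:doubling}
\forall t>0,\ \forall k\ge1,\qquad H(kt) & \le & H(t)+D_\star\log k.
\end{eqnarray}
Set $\xi_t:=\cI_t-H(t)$, and let $\xi_t^{(1)},\xi_t^{(2)},\ldots$ be independent copies of $\xi_t$. Lemma \ref{lm:max} and Jensen's inequality give $\EE[M]\le H(kt)+\log k$, so that
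\begin{eqnarray}
\label{eq:max}
\EE\left[\max_{j\le k}\xi_t^{(j)}\right] & \le & K\log k.
\end{eqnarray}
Since $\xi_t$ is centered, the case $k=2$ controls its negative part:
\begin{eqnarray}
\label{eq:L1}
\EE\left[(\xi_t)_-\right] & = & \frac12\EE|\xi_t|\ \le\ \frac12\EE\left|\xi_t^{(1)}-\xi_t^{(2)}\right|\ =\ \EE\left[\xi_t^{(1)}\vee\xi_t^{(2)}\right]\ \le\ K\log2.
\end{eqnarray}

We start with the upper tail. Suppose that $q:=\PP(\xi_t>\lambda K)$ is positive, and take $k:=\lceil1/q\rceil\le2/q$. The maximum of $k$ copies of $\xi_t$ exceeds $\lambda K$ with probability at least $1-1/e\ge1/2$, and its negative part is at most $(\xi_t^{(1)})_-$. Thus, (\ref{eq:max}) and (\ref{eq:L1}) give $\lambda K/2\le K\log(2k)\le K\log(4/q)$, that is,
\begin{eqnarray}
\label{eq:up}
\PP(\xi_t>\lambda K) & \le & 4e^{-\lambda/2}.
\end{eqnarray}

For the lower tail, we apply Lemma \ref{lm:max} with $t/k$ in place of $t$. By (\ref{eq:L1}) and Markov's inequality, $\PP(\xi_{t/k}<-2K)\le\frac12\log2\le1/e$. Consequently, each of the two events
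\begin{eqnarray*}
\left\{M<H(t/k)-2K\right\} & \textrm{and} & \left\{\cI_t<M-k-\log k\right\}
\end{eqnarray*}
has probability at most $e^{-k}$. Outside of their union, (\ref{eq:doubling}) implies
\begin{eqnarray*}
\xi_t & \ge & -K(2+\log k)-k\ \ge\ -3kK.
\end{eqnarray*}
Choosing $k=\lfloor\lambda/3\rfloor$, we obtain
\begin{eqnarray}
\label{eq:down}
\PP(\xi_t<-\lambda K) & \le & 6e^{-\lambda/3}
\end{eqnarray}
for $\lambda\ge3$, and this bound is trivial for $\lambda<3$. Adding (\ref{eq:up}) and (\ref{eq:down}) proves (\ref{eq:tails}). It follows that $V(t)\le K^2\int_0^\infty20\lambda e^{-\lambda/3}\,\dd\lambda=180K^2$.
\end{proof}

\section{Proof of Theorem \ref{th:groups}}
If $\dX$ is finite, then $Q=0$ and $V(t)\to0$, so all the claims hold. We henceforth assume that $\dX$ is infinite. The equivalence is proved in Section \ref{sec:growth}, and the limit is identified in Section \ref{sec:limit}. In Section \ref{sec:rigidity}, we carry Proposition \ref{pr:key} over to the scaling limit of the walk, where its equality case can be analyzed.

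\subsection{Volume growth}
\label{sec:growth}
Let $|x|$ denote the word length of $x$ with respect to the support of $\mu$, and $B(r)$ the ball of radius $r$. We will use three classical facts.
\begin{enumerate}
\item[F1.] If $\dX$ is not virtually nilpotent, then $|B(r)|/r^q\to\infty$ for every $q$. This is Gromov's theorem \cite{Gromov}, in the form given in \cite{DW}.
\item[F2.] If $|B(r)|\ge ar^q$ for some $a,q>0$ and all $r\ge1$, then $\max_xf_t(x)=O(t^{-q/2})$ as $t\to\infty$. This is due to Varopoulos, see \cite[Chapter VI]{VSC}.
\item[F3.] If $\dX$ is virtually nilpotent, then $\EE|X_t|=O(\sqrt t)$, by the Gaussian estimates of Hebisch and Saloff-Coste \cite{HSC}.
\end{enumerate}

If (i) holds, then (\ref{eq:limsup}) gives $H(t)=O(\log t)$. On the other hand, $H(t)\ge-\log\max_xf_t(x)$. By F1 and F2, the ratio $H(t)/\log t$ would diverge if $\dX$ were not virtually nilpotent. Hence (ii) holds.

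Conversely, assume (ii). Then F2 gives $H(t)\ge\frac Q2\log t-O(1)$. In the other direction, Gibbs' inequality with the reference weights $e^{-|x|/\sqrt t}$ yields
\begin{eqnarray*}
H(t) & \le & \frac{\EE|X_t|}{\sqrt t}+\log\sum_{x\in\dX}e^{-|x|/\sqrt t}.
\end{eqnarray*}
The first term is bounded by F3, and the sum is $O(t^{Q/2})$. Therefore,
\begin{eqnarray}
\label{eq:Hasymp}
H(t) & = & \frac Q2\log t+O(1),\qquad t\ge1.
\end{eqnarray}
By concavity, $tH'(t)\le2\left(H(t)-H(t/2)\right)$. The right-hand side is bounded for $t\ge2$ by (\ref{eq:Hasymp}), and is at most $2H(2)$ for $t\le2$. Thus $D_\star<\infty$, and Theorem \ref{th:main} gives (i).

\subsection{The limiting varentropy}
\label{sec:limit}
In the rest of the paper, $\dX$ is infinite and virtually nilpotent. We need the local limit theorem of Alexopoulos \cite{Alex1,Alex2}, in the following form.
\begin{enumerate}
\item[F4.] There exist positive integers $a_1\le\cdots\le a_n$ with sum $Q$, a map $\Phi\colon\dX\to\dR^n$, a constant $\kappa>0$ and a smooth, everywhere positive probability density $h$ on $\dR^n$ with the following properties. Write $\delta_\lambda(x):=(\lambda^{a_1}x_1,\ldots,\lambda^{a_n}x_n)$. As $t\to\infty$, the vector $Z_t:=\delta_{1/\sqrt t}\,\Phi(X_t)$ converges in law to a vector $Z$ with density $h$, and
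\begin{eqnarray*}
\sup_{x\in\dX}\left|t^{Q/2}f_t(x)-\kappa\,h\left(\delta_{1/\sqrt t}\,\Phi(x)\right)\right| & \longrightarrow & 0.
\end{eqnarray*}
Moreover, $a_n=1$ if and only if $\dX$ is virtually Abelian, and $h$ is then Gaussian.
\end{enumerate}
Here, $\dR^n$ is the graded nilpotent Lie group associated with $\dX$, in exponential coordinates, $a_n$ is its step, and $h$ is the heat kernel of a sub-Laplacian at time one; see \cite[Chapter IV]{VSC} for its smoothness and positivity. The results F2--F4 are usually stated in discrete time. They transfer to our setting by running the lazy walk at the jump times of a Poisson process of rate two.

By F4, the variable $t^{Q/2}f_t(X_t)$ converges in law to $\kappa h(Z)$, which is positive. Taking logarithms, we see that $\cI_t-\frac Q2\log t$ converges in law to $-\log\kappa-\log h(Z)$. By (\ref{eq:tails}) and (\ref{eq:Hasymp}), these variables have exponential tails, uniformly in $t\ge1$. Their moments therefore converge, and
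\begin{eqnarray*}
V(t) & \xrightarrow[t\to\infty]{} & v\ :=\ \Var\left(\log h(Z)\right)\ <\ \infty.
\end{eqnarray*}
Note that $v>0$, since $h$ is not constant. Inserting this convergence into (\ref{eq:key}) gives
\begin{eqnarray}
\label{eq:sigmalimit}
\limsup_{t\to\infty}\frac t{\sigma(t)} & \le & \sqrt v.
\end{eqnarray}
If $\dX$ is virtually Abelian, then $Z$ is a Gaussian vector of dimension $Q$, so that $v=Q/2$. It remains to show that $v\ge Q/2$ in general, and that equality forces $a_n=1$.

\subsection{Rigidity}
\label{sec:rigidity}
Let $\cA:=\sum_ia_ix_i\partial_i$ be the generator of the dilations $(\delta_\lambda)_{\lambda>0}$. The role of the score will be played by the smooth function
\begin{eqnarray}
\label{def:U}
U & := & -\frac12\left(Q+\cA\log h\right).
\end{eqnarray}
Indeed, the vector field $\cA$ has divergence $Q$, so an integration by parts gives
\begin{eqnarray}
\label{eq:IBP}
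\forall\psi\in C_c^\infty(\dR^n),\qquad\EE\left[U(Z)\psi(Z)\right] & = & \frac12\EE\left[\cA\psi(Z)\right].
\end{eqnarray}

\begin{lemma}[The limiting score]\label{lm:score}
We have
\begin{eqnarray*}
\EE\left[U^2(Z)\right]\ \le\ v,\qquad\EE\left[U(Z)\right]\ =\ 0,\qquad\EE\left[U(Z)\log h(Z)\right]\ =\ -\frac Q2.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Fix $\psi\in C_c^\infty(\dR^n)$ and $\lambda>1$. We apply (\ref{eq:speed}) to the function $\varphi:=\psi\circ\delta_{1/\sqrt t}\circ\Phi$, and integrate from time $t$ to time $\lambda t$. Since $\varphi(X_{rt})=\psi(\delta_{\sqrt r}Z_{rt})$, we obtain
\begin{eqnarray*}
\left|\EE\left[\psi(\delta_{\sqrt\lambda}Z_{\lambda t})\right]-\EE\left[\psi(Z_t)\right]\right| & \le & \int_1^\lambda\frac t{\sigma(rt)}\sqrt{\EE\left[\psi^2(\delta_{\sqrt r}Z_{rt})\right]}\,\dd r.
\end{eqnarray*}
Sending $t\to\infty$, and using F4, (\ref{eq:sigmalimit}) and dominated convergence, we get
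\begin{eqnarray*}
\left|\EE\left[\psi(\delta_{\sqrt\lambda}Z)\right]-\EE\left[\psi(Z)\right]\right| & \le & \sqrt v\int_1^\lambda\sqrt{\EE\left[\psi^2(\delta_{\sqrt r}Z)\right]}\,\frac{\dd r}r.
\end{eqnarray*}
We now divide by $\lambda-1$ and let $\lambda\to1$. In view of (\ref{eq:IBP}), the result is
\begin{eqnarray*}
\left|\EE\left[U(Z)\psi(Z)\right]\right| & \le & \sqrt{v\,\EE\left[\psi^2(Z)\right]}.
\end{eqnarray*}
Choose $\chi\in C_c^\infty(\dR^n)$ with values in $[0,1]$ and equal to $1$ near the origin, and set $\chi_R:=\chi\circ\delta_{1/R}$. Taking $\psi=\chi_R^2U$ shows that $\EE[\chi_R^2(Z)U^2(Z)]\le v$, and the first claim follows from Fatou's Lemma as $R\to\infty$.

Next, the functions $\cA\chi_R=(\cA\chi)\circ\delta_{1/R}$ are uniformly bounded and tend to $0$ pointwise. Moreover, $U(Z)$, $\log h(Z)$ and $\cA\log h(Z)=-2U(Z)-Q$ are all square-integrable. We may thus apply (\ref{eq:IBP}) to $\psi=\chi_R$ and to $\psi=\chi_R\log h$, and let $R\to\infty$ by dominated convergence. This gives $\EE[U(Z)]=0$, and then
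\begin{eqnarray*}
\EE\left[U(Z)\log h(Z)\right] & = & \frac12\EE\left[\cA\log h(Z)\right]\ =\ -\frac Q2,
\end{eqnarray*}
as desired.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:groups}]
Set $b:=\EE[\log h(Z)]$. Expanding the square and using Lemma \ref{lm:score}, we find
\begin{eqnarray*}
\EE\left[\left(U(Z)+\log h(Z)-b\right)^2\right] & \le & 2v-Q.
\end{eqnarray*}
Hence $v\ge Q/2$. Suppose that equality holds. Since $h$ is smooth and positive, we must then have $U+\log h=b$ everywhere on $\dR^n$. By (\ref{def:U}), this means that the smooth function $g:=\log h-b-Q/2$ solves $\cA g=2g$. Equivalently,
\begin{eqnarray*}
\forall x\in\dR^n,\ \forall\lambda>0,\qquad g(\delta_\lambda x) & = & \lambda^2g(x).
\end{eqnarray*}
Differentiating twice with respect to the last coordinate gives
\begin{eqnarray*}
(\partial_n^2g)(x) & = & \lambda^{2a_n-2}\,(\partial_n^2g)(\delta_\lambda x).
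\end{eqnarray*}
If $a_n\ge2$, the right-hand side vanishes as $\lambda\to0$, because $g$ is smooth at the origin. The function $\log h$ is then affine in $x_n$, so $h$ has infinite integral along every line parallel to the last axis. This is impossible for a probability density. Therefore $a_n=1$, and $\dX$ is virtually Abelian.
\end{proof}

\end{document}
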